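# Base change for sheaves on $\mathrm{Bun}_G$, and the reduction of categorical local Langlands to groups with connected centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zou proved the categorical conjecture of Fargues–Scholze for tori. We extend his theorem to a relative statement for all reductive groups. If $G\to H$ induces an isomorphism of adjoint groups, then sheaves on $\mathrm{Bun}_H$ are obtained from sheaves on $\mathrm{Bun}_G$ by base change along the stacks of $L$-parameters. This holds unconditionally and with integral coefficients. It reduces the categorical conjecture to groups with connected centre, and gives new unconditional cases over an open set of parameters for $\mathrm{SL}_n$.

## 1. Introduction

Let $E$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$, and let $\ell\ne p$. The coefficient ring $\Lambda$ is either a field containing $\mathbb Q_\ell(\sqrt q)$, or the ring of integers of a discretely valued algebraic extension of $\mathbb Q_\ell(\sqrt q)$.

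For a connected reductive group $G/E$ put $n_G=|\pi_1(\hat G)_{\rm tors}|$. We always assume $n_G\in\Lambda^\times$, the hypothesis under which [FS] constructs the spectral action. Put $\mathrm{Par}_G=[Z^1(W_E,\hat G)_\Lambda/\hat G]$ and
$$\mathcal D_G=\mathcal D_{\rm lis}(\mathrm{Bun}_G,\Lambda),\qquad \mathcal R_G=\mathrm{Ind}\,\mathrm{Perf}^{\rm qc}(\mathrm{Par}_G),\qquad \mathcal C_G=\mathrm{Ind}\,\mathrm{Coh}^{\rm qc}_{\rm Nilp}(\mathrm{Par}_G).$$
The spectral action $*$ makes $\mathcal D_G$ an $\mathcal R_G$-module.

Suppose $G$ is quasi-split, with a $\Lambda$-valued Whittaker datum $(U,\psi)$. Let $\mathcal W_G\in\mathcal D_G$ be the extension by zero of $\text{c-ind}_{U(E)}^{G(E)}\psi$, and put $a_G=(-)*\mathcal W_G:\mathcal R_G\to\mathcal D_G$. The conjecture of [FS] is:

> $\mathrm{CLL}(G,\psi)$: there is an $\mathcal R_G$-linear equivalence $\mathcal D_G\simeq\mathcal C_G$ taking $\mathcal W_G$ to $\mathcal O$.

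### Previous results

* Zou [Z1] proved the conjecture for tori, integrally. Fu [Fu] gave a Fourier–Mukai version, and Dillery–Eteve [DE] a version for rigid inner forms of tori.
* For $\mathrm{GL}_n$ over a $p$-adic field, Zou [Z2] proved it integrally over the parameters of Langlands–Shahidi type. Hansen–Mann [HM] proved it over $\overline{\mathbb Q}_\ell$, assuming a compatibility (Eis) with Eisenstein series. See [HSX, Ca] for related work on other groups.
* Zou [Z3] showed that it passes from $G$ to $G/D$ when $D$ is a central torus with $H^1(E,D)=0$. This holds in characteristic $0$, and integrally over the Langlands–Shahidi locus, where it gives the case of $\mathrm{PGL}_n$. According to [DE], removal of the $H^1$ condition has been announced.

The introduction of [DE] states that reducing the conjecture to groups with connected centre is an open problem.

### New results

An *ad-isomorphism* is a homomorphism $f:G\to H$ that maps centre to centre and induces $G_{\rm ad}\cong H_{\rm ad}$. It gives maps $f:\mathrm{Bun}_G\to\mathrm{Bun}_H$ and $\varphi:\mathrm{Par}_H\to\mathrm{Par}_G$, and it identifies Whittaker data. We have $n_H\mid n_G$, because $n_G$ is the index of the image of the cocharacter lattice of $G$ in that of $G_{\rm ad}$.

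**Theorem A.** *For every ad-isomorphism $f:G\to H$, the pullback $f^*$ is $\mathcal R_G$-linear and induces equivalences of $\mathcal R_H$-modules*
$$\mathcal D_H\ \simeq\ \mathrm{Fun}_{\mathcal R_G}(\mathcal R_H,\mathcal D_G)\ \simeq\ \mathcal R_H\otimes_{\mathcal R_G}\mathcal D_G .$$
*If $G$ is quasi-split, then $\mathcal W_H$ corresponds to $\mathcal O\otimes\mathcal W_G$.*

The main theorem of [Z1] is the case $G=1$, and we use it as an input. Theorem A allows arbitrary central isogenies and the inclusion of the derived group. In particular, the module $\mathcal D_{G_{\rm sc}}$ determines $\mathcal D_G$ whenever $n_{G_{\rm sc}}\in\Lambda^\times$. Here $G_{\rm sc}$ is the simply connected cover of $G_{\rm der}$.

Let $Y_G=Z^1(W_E,\hat G)/\!/\hat G$. For an open subset $\Omega\subset Y_G$, "over $\Omega$" means after applying $-\otimes_{\mathrm{QCoh}(Y_G)}\mathrm{QCoh}(\Omega)$.

**Theorem B.** *Let $f:G\to H$ be an ad-isomorphism of quasi-split groups.*

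1. *If $\Lambda$ is a field, then $\mathrm{CLL}(G,\psi)$ implies $\mathrm{CLL}(H,\psi)$.*
2. *If $f$ is a closed immersion, then $\mathrm{CLL}(H,\psi)$ implies $\mathrm{CLL}(G,\psi)$, for every $\Lambda$.*
3. *Let $\Omega\subset Y_G$ be open, with preimage $\Omega'\subset Y_H$. If $a_G$ is an equivalence over $\Omega$, then $a_H$ is an equivalence over $\Omega'$. The converse holds if $f$ is a closed immersion.*

**Corollary C.**

1. *For every $\Lambda$, the conjecture reduces to groups whose centre is an induced torus.*
2. *If $\Lambda$ is a field, the truth of $\mathrm{CLL}(G,\psi)$ depends only on $G_{\rm der}$, and not on $\psi$. It follows from the conjecture for $G_{\rm sc}$.*
3. *Let $E/\mathbb Q_p$ be finite and $\Lambda=\overline{\mathbb Q}_\ell$. Hypothesis (Eis) of [HM] for $\mathrm{GL}_n$ implies the conjecture for every $G$ with $G_{\rm sc}\cong\mathrm{SL}_n$.*

Part 1 solves the problem stated in [DE].

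A sum $\bigoplus\phi_i$ of irreducible representations of $W_E$ has *Langlands–Shahidi type* if $\phi_i\not\cong\phi_j$ and $\phi_i\not\cong\phi_j(1)$ for $i\neq j$.

**Corollary D (unconditional).** *Let $E/\mathbb Q_p$ be finite, $n\in\Lambda^\times$, and $G_{\rm sc}\cong\mathrm{SL}_n$. Let $\Omega_G\subset Y_G$ be the set of parameters whose projection to $\mathrm{PGL}_n$ has a lift of Langlands–Shahidi type. Then $\Omega_G$ is open, and $\mathrm{CLL}(G,\psi)$ holds over $\Omega_G$ for every $\psi$.*

We do not prove B(1) integrally, and C(3) remains conditional on (Eis).

The proof compares $f$ with its base change along itself. That base change splits off a torus, so Zou's theorem applies to it. For global geometric Langlands, change of isogeny was treated by Gaitsgory–Raskin [GRa] using a 2-categorical Fourier–Mukai transform.

## 2. Inputs

Module categories are stable and presentable, and linear functors preserve colimits. We write $\mathrm{Hom}$ for derived Hom.

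A *level* is an open subgroup $P$ of wild inertia, normal in $W_E$, that acts trivially on the dual groups under discussion. There is a finitely presented dense subgroup $W\subset W_E/P$ with
$$Z_G^P:=Z^1(W_E/P,\hat G)=Z^1(W,\hat G).$$
This is an affine flat local complete intersection over $\Lambda$ [FS, VIII.1.3]. The stacks $\mathrm{Par}_G^P=[Z^P_G/\hat G]$ are open and closed in $\mathrm{Par}_G$ and exhaust it.

Every $\mathcal R_G$-module is a product over the components of $\mathrm{Par}_G$. A superscript $P$ denotes the factor belonging to $\mathrm{Par}_G^P$, and $e_P$ denotes the projection onto it. Every compact object of $\mathcal D_G$ lies in some $\mathcal D_G^P$ [FS, IX.5.1].

We use the following results.

**(F1)** [FS, VIII.5.1, X.1, X.3]. The category $\mathrm{Perf}(\mathrm{Par}_G^P)$ is generated by representations of $\hat G$. As a symmetric monoidal idempotent-complete stable $\Lambda$-linear category, it is the colimit over $BW$ of the local system with fibre $\mathrm{Perf}(B\hat G)$.

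**(F2)** [FS, X.1.1, X.3.1]. Let $W$ act through a finite quotient $Q$. Let $\mathcal E$ be an idempotent-complete stable $\Lambda$-linear monoidal category. Exact $\Lambda$-linear monoidal functors $\mathrm{Perf}(\mathrm{Par}^P_G)\to\mathcal E$ are naturally equivalent to *Hecke data*. These are exact $\mathrm{Rep}(Q^I)$-linear monoidal functors $\mathrm{Rep}((\hat G\rtimes Q)^I)\to\mathcal E^{BW^I}$, functorial in finite sets $I$.

In [FS] this is stated for $\mathcal E=\mathrm{End}(\mathcal M)$, but the proof does not use that form. One replaces $BW$ by a variable anima over $BQ$, and $\mathrm{Perf}(\mathrm{Par}_G^P)$ by the corresponding colimit in (F1). Both sides then send sifted colimits to limits, and they agree on finite sets by the Yoneda lemma.

**(F3)** [FS, VII.3.1, VII.7.10]. On solid sheaves, every pullback $g^*$ has a left adjoint $g_\natural$ satisfying base change and the projection formula. Exterior product gives $\mathcal D_G\otimes_\Lambda\mathcal D_{G'}\simeq\mathcal D_{G\times G'}$.

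**(F4)** [FS, V.3, VII.7.2, VII.7.4]. For $b\in B(G)$ there is a chart $\tilde M_b/G_b(E)\to\mathrm{Bun}_G$. For open pro-$p$ subgroups $J\subset G_b(E)$, the objects
$$A^b_J=(\tilde M_b/J\to\mathrm{Bun}_G)_\natural\Lambda$$
are compact generators of $\mathcal D_G$. Restriction to the split point of the chart gives
$$\mathrm{Hom}(A_J^b,B)=R\Gamma(\tilde M_b/J,B)=(B_b)^J,$$
where $B_b$ is the stalk at $b$.

The space $\tilde M_b$ classifies filtered bundles with a fixed associated graded, that is, torsors under a twisted unipotent radical. Hence an ad-isomorphism $f$ identifies $\tilde M_b$ with $\tilde M_{f(b)}$, equivariantly and compatibly with $\mathrm{Bun}_G\to\mathrm{Bun}_H$.

**(T)** [Z1, Theorem 6.4.1, Lemma 6.3.3]. For a torus $T$ and a level $P$, there is an open pro-$p$ subgroup $K_P\subset T(E)$ with $\mathcal D_T^P=\prod_{B(T)}D(T(E)/K_P,\Lambda)$. Acting on $\Lambda[T(E)/K_P]$, placed on the neutral component, gives $\mathcal R_T^P\simeq\mathcal D_T^P$.

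In the notation of [Z1], $K_P=\Theta(\bar P)$, where $\bar P$ is the image of $P$ in the multiplicative group of the splitting field. It is pro-$p$ by the proof of [Z1, Lemma 4.4.2].

We also need the computations of [FS, IX.6.1–2] at the level of module categories.

**Proposition 2.1.** *For an ad-isomorphism $f:G\to H$, the functor $f^*:\mathcal D_H\to\mathcal D_G$ is $\mathcal R_G$-linear, compatibly with composition of ad-isomorphisms. The equivalence in (F3) is linear over $\mathcal R_G$ and over $\mathcal R_{G'}$.*

*Proof.* Fix a finite set $I$ and work over $(\mathrm{Div}^1)^I$. Let $S_V$ be the solid Satake kernel of a representation $V$. Factor the map $r$ of local Hecke stacks as
$$L^+G\backslash \mathrm{Gr}_G\xrightarrow{r_1}L^+G\backslash\mathrm{Gr}_H\xrightarrow{r_2}L^+H\backslash\mathrm{Gr}_H,$$
where the Grassmannians parametrize modifications of the output bundle.

Compatibility of geometric Satake with $f$ [FS, proofs of VI.11.1 and IX.6.1] gives $r_{1\natural}S_V\cong r_2^*S_{V|\hat H}$. This isomorphism is characterized by inducing the identity of $V$ under the Satake fibre functor. Let $\alpha_V:S_V\to r^*S_{V|\hat H}$ be its adjoint.

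The spaces $\mathrm{Map}(S_V,r^*S_{V'})=\mathrm{Map}(r_{1\natural}S_V,r_2^*S_{V'})$ are mapping spaces between perverse Satake sheaves. They are therefore discrete, and the fibre functor is injective on them. So $\alpha$ is compatible with convolution, with $\mathrm{Rep}(Q^I)$, with change of $I$, and with composition in $f$. By discreteness, all higher coherences are automatic.

On a stack of chains of $n$ modifications, let $p_i$ be the $i$-th modification and $c$ the composite. The convolution of kernels $K_1,\dots,K_n$, and its action on a sheaf $B$, corepresent respectively
$$\mathrm{Map}\Big(\bigotimes p_i^*K_i,\ c^*(-)\Big),\qquad \mathrm{Map}\Big(\bigotimes p_i^*K_i\otimes h_{\rm in}^*B,\ h_{\rm out}^*(-)\Big).$$
These spaces and their composition laws involve only pullbacks and tensor products. Hence pullback along a map of Hecke groupoids is lax monoidal and lax linear, functorially in that map. Together with $\alpha$, this gives a coherent system of maps
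$$T_Vf^*B\to f^*T_{V|\hat H}B.$$
By Beauville–Laszlo gluing, $\mathrm{Hck}_G\to\mathrm{Hck}_H\times_{h_{\rm out},\mathrm{Bun}_H}\mathrm{Bun}_G$ is a base change of $r_1$. Base change and the projection formula show that these maps are isomorphisms.

In particular $f^*$ commutes with excursion operators, so it maps $\mathcal D_H^P$ to $\mathcal D_G^P$. We have obtained Hecke data valued in the monoidal category of endomorphisms of the diagram $\mathcal D_H^P\to\mathcal D_G^P$. Now (F2) makes $f^*$ linear. Applying (F2) to a diagram of two composable pullbacks gives compatibility with composition.

For a product, the Hecke correspondence of $V\boxtimes1$ is that of $V$ times the identity of $\mathrm{Bun}_{G'}$. The projection formula and (F2) give the last assertion. ∎

## 3. Base change in a square

Call a symmetric monoidal category *rigid* if it is compactly generated and its compact objects are exactly its dualizable objects. The categories $\mathcal R_G^P$ are rigid. We use two standard facts [GR, Ch. 1, §9].

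* Over a rigid $R$, left adjoints and colimit-preserving right adjoints of linear functors are linear.
* For a map $\varphi^*:R\to R'$ of rigid categories, with right adjoint $\varphi_*$, there is a natural equivalence $\mathrm{Fun}_R(R',M)\simeq R'\otimes_RM$. Evaluation at the unit, $\mathrm{ev}$, corresponds to $\varphi_*\otimes\mathrm{id}$.

The second fact, applied on each component of $\mathrm{Par}_H$, gives the second equivalence in Theorem A.

Let $M$ and $M'$ be compactly generated modules over $R$ and $R'$. An $R$-linear functor $u:M'\to M$ lifts uniquely to an $R'$-linear functor
$$\Psi:M'\to\mathrm{Fun}_R(R',M),\qquad B\mapsto\big(F\mapsto u(F*B)\big).$$
If $u$ has a left adjoint $L$, then $\Psi$ has the left adjoint $\Phi(F\otimes A)=F*LA$. Indeed, $\Phi$ preserves compact objects, so its right adjoint is an $R'$-linear lift of $u$. We write $\eta:\mathrm{id}\to\Psi\Phi$ for the unit.

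**Lemma 3.1.** *Let $R_3=R_1\otimes_{R_0}R_2$ be a pushout of rigid categories, and let $M_i$ be compactly generated $R_i$-modules. Let $u_{ij}:M_j\to M_i$ be $R_i$-linear functors for $ij=01,02,13,23$, with an $R_0$-linear isomorphism $u_{01}u_{13}\cong u_{02}u_{23}$.*

*Suppose that $u_{01}$ and $u_{23}$ have left adjoints, and that the mate $L_{01}u_{02}\to u_{13}L_{23}$ is invertible. Put*
$$w=\mathrm{id}\otimes u_{02}:\ R_3\otimes_{R_2}M_2=R_1\otimes_{R_0}M_2\longrightarrow R_1\otimes_{R_0}M_0.$$
*Then, for every object $X$, the map $\eta_{01}(wX)$ is invertible if and only if $w(\eta_{23}(X))$ is.*

*Proof.* Uniqueness of $R_1$-linear lifts gives $\Psi_{01}u_{13}\cong w\Psi_{23}$. Its mate $\beta:\Phi_{01}w\to u_{13}\Phi_{23}$ is $R_1$-linear. Mates are compatible with pasting, so on objects $1\otimes B$ the map $\beta$ is the given mate. These objects generate the $R_1$-module, so $\beta$ is invertible. By the triangle identity, the composite
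$$w\xrightarrow{\eta_{01}w}\Psi_{01}\Phi_{01}w\xrightarrow{\ \beta\ }\Psi_{01}u_{13}\Phi_{23}\cong w\Psi_{23}\Phi_{23}$$
equals $w\eta_{23}$. ∎

We apply this to two cartesian squares of groups. The corners are numbered $0,1$ in the top row and $2,3$ in the bottom row.
$$
\text{(I)}\quad\begin{array}{ccc}G&\xrightarrow{\ f\ }&H\\ {\scriptstyle f}\downarrow&&\downarrow{\scriptstyle\gamma}\\ H&\xrightarrow{\ \iota\ }&H\times C\end{array}
\qquad\qquad
\text{(II)}\quad\begin{array}{ccc}G\times D&\xrightarrow{\ \mathrm{pr}\ }&G\\ {\scriptstyle m}\downarrow&&\downarrow{\scriptstyle f}\\ G&\xrightarrow{\ f\ }&H\end{array}
$$
In (I), $f$ is a closed immersion with quotient torus $d:H\to C$, and $\iota=(\mathrm{id},1)$, $\gamma=(\mathrm{id},d)$. Dually, $\hat H$ is a central extension of $\hat G$ by $\hat C$. In (II), $H=G/D$ for a central torus $D$, and $m$ is multiplication. Dually, $\hat H=\ker(\hat G\to\hat D)$.

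**Lemma 3.2.** *In case (I), for every $\chi\in X^*(\hat C)$ there is a finite free representation $V$ of $\hat H$, of rank invertible in $\Lambda$, on which $\hat C$ acts by $\chi$. In particular $1$ is a retract of $V^\vee\otimes V$.*

*Proof.* Let $V_0$ be a Weyl module whose highest weight restricts to $\chi$. This suffices if $\Lambda$ is a field. Otherwise write $\mathrm{rk}\,V_0=\ell^at$ with $\ell\nmid t$. Then $V_1=\bigwedge^{\ell^a}V_0$ has $\hat C$-weight $\ell^a\chi$ and rank $\binom{\ell^at}{\ell^a}\equiv t\pmod\ell$.

The cokernel of $X^*(\hat H)\to X^*(\hat C)$ is the character group of $\ker(\hat H_{\rm der}\to\hat G_{\rm der})$, so $n_G$ kills it. Choose $k\geq1$ with $k\ell^a\equiv1\pmod{n_G}$, and twist $V_1^{\otimes k}$ by a suitable character of $\hat H$. ∎

**Lemma 3.3.** *Both squares give pushouts of the categories $\mathcal R^P$. Also $\mathcal R^P_{G\times T}=\mathcal R_G^P\otimes_\Lambda\mathcal R_T^P$ for a torus $T$.*

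*Proof.* By (F1) it suffices to prove the same statements for $\mathcal I(\hat G)=\mathrm{Ind}\,\mathrm{Perf}(B\hat G)$. The product formula follows from the weight decomposition for $\hat T$.

(I) Decompose $\mathcal I=\mathcal I(\hat H)=\bigoplus_\chi\mathcal I_\chi$ by $\hat C$-weights. Then $\mathcal I_0=\mathcal I(\hat G)$. The functor $\mathcal I\otimes_{\mathcal I_0}\mathcal I\to\mathcal I(\hat H\times\hat C)$ is the sum over $\chi$ of the multiplication functors $\mathcal I_\chi\otimes_{\mathcal I_0}\mathcal I\to\mathcal I$.

Take $V$ as in Lemma 3.2. It generates $\mathcal I_\chi$ as an $\mathcal I_0$-module, and $\mathcal I$ as an $\mathcal I$-module. By Barr–Beck,
$$\mathcal I_\chi\otimes_{\mathcal I_0}\mathcal I=\mathrm{Mod}_{V^\vee\otimes V}(\mathcal I_0)\otimes_{\mathcal I_0}\mathcal I=\mathrm{Mod}_{V^\vee\otimes V}(\mathcal I)\simeq\mathcal I.$$

(II) The pushout is $\mathcal I(\hat G)\otimes_{\mathcal I(\hat D)}D(\Lambda)=\mathrm{Mod}_{\mathcal O(\hat D)}(\mathcal I(\hat G))$. Its functor to $\mathcal I(\hat H)$ is fully faithful by Shapiro's lemma:
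$$\mathrm{Hom}_{\hat H}(V,V')=\bigoplus_{\chi\in X^*(\hat D)}\mathrm{Hom}_{\hat G}(V,V'\otimes\chi).$$
It is essentially surjective because Weyl modules generate $\mathrm{Perf}(B\hat H)$, and each of them extends to $\hat G$. ∎

## 4. Proof of Theorem A

Call $f$ *good* if the lift $\Psi_f:\mathcal D_H\to\mathrm{Fun}_{\mathcal R_G}(\mathcal R_H,\mathcal D_G)$ of $f^*$ is an equivalence. This can be checked one level at a time. For $g:H\to H'$ we have $\Psi_{gf}=\mathrm{Fun}_{\mathcal R_H}(\mathcal R_{H'},\Psi_f)\circ\Psi_g$. Hence
$$\text{if $f$ is good, then $g$ is good if and only if $gf$ is.}\tag{1}$$

### Step 1. The inclusion $\iota:G\to G\times T$ is good

By Proposition 2.1, $\mathcal D^P_{G\times T}=\mathcal D_G^P\otimes\mathcal D_T^P$. At level $P$, the left adjoint of $\iota^*$ is $A\mapsto A\boxtimes\Lambda[T(E)/K_P]$. By Lemma 3.3, $\Phi_\iota$ is the identity of $\mathcal D_G^P$ tensored with the equivalence (T). So $\iota$ is good. By (1), the projection $\mathrm{pr}:G\times T\to G$ is good too.

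### Step 2. Quotients by central tori are good

Consider square (II). For $J$ as in (F4), the subgroup $f(J)\subset H_{f(b)}(E)$ is open. The map $\tilde M_b/J\to\tilde M_b/f(J)$ is a gerbe under a pro-$p$ group. Hence $f_\natural A^b_J=A^{f(b)}_{f(J)}$, so $f_\natural$ preserves lisse sheaves and is left adjoint to $f^*$ on them.

Since $\hat H\subset\hat G$, the functor $f^*$ commutes with $e_P$, so $f_\natural$ preserves level $P$. The same statements hold for $\mathrm{pr}$.

Square (II) stays cartesian after applying $\mathrm{Bun}$. Thus $\mathrm{pr}_\natural m^*\to f^*f_\natural$ is invertible by (F3), and Lemma 3.1 applies.

The unit $\eta_{01}$ is invertible by Step 1. The functor $w=\mathrm{Fun}_{R_0}(R_1,m^*)$ is conservative because $m$ has a section. Therefore $\Phi_f$ is fully faithful. The map $\mathrm{Bun}_G\to\mathrm{Bun}_H$ is surjective [FS, III.2.10], so $f^*$ and hence $\Psi_f$ are conservative. A fully faithful functor with conservative right adjoint is an equivalence, so $f$ is good.

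### Step 3. Closed immersions are good

Consider square (I). Here $f_\natural$ need not preserve lisse sheaves, so we construct the left adjoint at each level.

Let $X\subset\mathrm{Bun}_H$ be the open and closed preimage of the neutral component $BC(E)\subset\mathrm{Bun}_C$. For a compact subgroup $K\subset C(E)$ that is open or trivial, put $X_K=X\times_{BC(E)}BK$. Then $X_1=\mathrm{Bun}_G$ is a $C(E)$-torsor over $X$.

For $B',B\in\mathcal D_H$ put $h_K(B',B)=\mathrm{Hom}(B'|_{X_K},B|_{X_K})$. Thus
$$h_1(B',B)=\mathrm{Hom}(f^*B',f^*B),\qquad h_K(B',B)=\mathrm{Hom}\big(B'\otimes d^*\Lambda[C(E)/K],B\big)\quad(K\text{ open}).$$

Every point of $X$ has the form $f(b)$. Let $J\subset H_{f(b)}(E)$ be open and pro-$p$. Then $d(J)$ is open in $C(E)$. For $K\subset d(J)$ put $J_K=J\cap d^{-1}(K)$, so that $J_1=J\cap G_b(E)$.

The map $d$ kills unipotent radicals, so $\tilde M_b/J\to BC(E)$ factors through $BJ$. Choosing coset representatives, we obtain
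$$(\tilde M_b/J)\times_XX_K=\coprod_{C(E)/d(J)}\tilde M_b/J_K\tag{2}$$
over $\mathrm{Bun}_H$, compatibly in $K$.

For $K=1$, the identity coset shows that $A^b_{J_1}$ is a summand of $f^*A_J^{f(b)}$. The groups $J_1$ are cofinal among the open subgroups of $G_b(E)$. Hence
$$\text{the objects $f^*B$, for $B\in\mathcal D_H^P$ and varying $P$, generate $\mathcal D_G$.}\tag{3}$$

Let $K_P\subset C(E)$ be as in (T).

**Lemma 4.1.** *For $B',B\in\mathcal D_H^P$, restriction $h_{K_P}(B',B)\to h_1(B',B)$ is an isomorphism. Moreover, for $b$ and $J$ as above, $(B_{f(b)})^{J_K}=(B_{f(b)})^{J_1}$ for all sufficiently small open $K$.*

*Proof.* Let $K\subset K_P$ be open, and let $N$ be the kernel of $\Lambda[C(E)/K]\to\Lambda[C(E)/K_P]$. Then $N^{K_P}=0$, so $e_PN=0$ by (T).

The map on parameters dual to $\gamma$ is twisting, $\mathrm{Par}_H\times\mathrm{Par}_C\to\mathrm{Par}_H$. A parameter trivial on $P$, twisted by one that is nontrivial on $P$, is nontrivial on $P$. Since $B'\otimes d^*N=\gamma^*(B'\boxtimes N)$, Proposition 2.1 gives $e_P(B'\otimes d^*N)=0$. Therefore
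$$h_{K_P}(B',B)\xrightarrow{\ \sim\ }h_K(B',B)\qquad\text{for all open }K\subset K_P.\tag{4}$$

Now let $A=A_J^{f(b)}$, and choose a level $P'\subset P$ with $A\in\mathcal D_H^{P'}$. By (2) and (F4), applied to $H$ for open $K$ and to $G$ for $K=1$,
$$h_K(A,B)=\prod_{C(E)/d(J)}(B_{f(b)})^{J_K}.$$
The restriction maps act factor by factor. By (4) at level $P'$, they are isomorphisms for small open $K$. Smoothness gives $\varinjlim_K(B_{f(b)})^{J_K}=(B_{f(b)})^{J_1}$. This proves the second assertion, and shows that $h_K(A,B)=h_1(A,B)$ for small open $K$.

Passing to the summand $e_PA$ and using (4) proves the first assertion for $B'=e_PA$. For generators attached to points outside $X$, both sides vanish. Both sides turn colimits in $B'$ into limits, so the assertion holds for all $B'$. ∎

*Existence of the left adjoint.* Let $B'\in\mathcal D_H^{P'}$ with $P'\subset P$. By Lemma 4.1, the functor $\mathrm{Hom}(f^*B',f^*(-))$ on $\mathcal D_H^P$ is corepresented by $e_P(B'\otimes d^*\Lambda[C(E)/K_{P'}])$. The objects $A$ for which $\mathrm{Hom}(A,f^*(-))$ is corepresentable are closed under shifts and colimits. By (3), $f^*:\mathcal D_H^P\to\mathcal D_G^P$ has a left adjoint $L_f$.

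*Full faithfulness.* By Step 1, $\gamma^*L_\iota B'=B'\otimes d^*\Lambda[C(E)/K_P]$ for $B'\in\mathcal D_H^P$. The mate $L_ff^*B'\to\gamma^*L_\iota B'$ is adjoint to the map
$$f^*B'\to f^*B'\otimes\Lambda[C(E)/K_P]$$
given by the identity coset. Applying $\mathrm{Hom}(-,B)$ to the mate therefore gives the restriction $h_{K_P}\to h_1$. By Lemma 4.1 the mate is invertible.

Since $\iota$ is good, Lemma 3.1 shows that $\eta_f$ is invertible on $F\otimes f^*B$ for $F\in\mathcal R_H^P$ and $B\in\mathcal D_H^P$. The adjunction at level $P$ is a direct factor of the adjunction at any level $P'\subset P$. So the same holds for $B$ of any level. These objects generate by (3), and $\Psi_f\Phi_f$ preserves colimits. Thus $\Phi_f$ is fully faithful.

*Conservativity.* Suppose $\Psi_f(B)=0$. Then $f^*(V*B)=0$, so $V*B$ vanishes on $X$, for every representation $V$ of $\hat H$.

Write $B=\bigoplus B_\alpha$ according to $\alpha\in\pi_0(\mathrm{Bun}_C)$, which is the group of Galois coinvariants of $X^*(\hat C)$. A representation of $\hat C$-weight $\chi$ shifts this grading by the class of $-\chi$ [Z1, Lemmas 5.3.2–3]. Choose $\chi$ lifting $\alpha$, and $V$ as in Lemma 3.2. Then $V*B_\alpha=0$. But $B_\alpha$ is a retract of $V^\vee*V*B_\alpha$, so $B_\alpha=0$. Hence $\Psi_f$ is conservative, and $f$ is good.

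### Step 4. Every ad-isomorphism is good

Let $T\subset H$ be a maximal torus, acting on $G$ through $H_{\rm ad}=G_{\rm ad}$. Factor $f$ as
$$G\hookrightarrow G\rtimes T\longrightarrow H,\qquad (g,t)\mapsto f(g)t.$$
The first map is a closed immersion with torus quotient. The second is surjective, and its kernel is central and isomorphic to the maximal torus $f^{-1}(T)$ of $G$. Steps 2 and 3 and (1) show that $f$ is good.

### Step 5. Whittaker sheaves

Define $f_!A=\Psi_f^{-1}(\mathcal O\otimes A)$. Then $e_Pf_!$ is left adjoint to $f^*|_{\mathcal D_H^P}$, and $f_!$ is compatible with composition. We must show $f_!\mathcal W_G\cong\mathcal W_H$. It suffices to treat cases (I) and (II). For $B\in\mathcal D_H^P$, let $\pi\in D(H(E),\Lambda)$ be its stalk at the trivial bundle.

In case (I), choose a Haar measure on $H(E)/G(E)$ giving an open pro-$p$ subgroup volume $1$. Integration gives a map
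$$\text{c-ind}_{G(E)}^{H(E)}\pi=C_c^\infty(H(E)/G(E))\otimes\pi\to\pi.$$
For $\sigma\in D(G(E),\Lambda)$ this yields a natural map
$$\mathrm{Hom}_{G(E)}(\sigma,\pi)\to\mathrm{Hom}_{H(E)}\big(\text{c-ind}_{G(E)}^{H(E)}\sigma,\pi\big).$$
For $\sigma=\Lambda[G(E)/J_1]$ it is the averaging map $\pi^{J_1}\to\varprojlim_K\pi^{J_K}$. This is an isomorphism by Lemma 4.1. These $\sigma$ generate, so the map is always an isomorphism. Now take $\sigma=\text{c-ind}_{U(E)}^{G(E)}\psi$ and use transitivity of compact induction.

In case (II), the left adjoint of restriction from $H(E)$ to $G(E)$ is derived $D(E)$-coinvariants, followed by compact induction from the open subgroup $G(E)/D(E)$. A continuous section of $G(E)\to U(E)D(E)\backslash G(E)$ shows that $\text{c-ind}_{U(E)}^{G(E)}\psi$ is a direct sum of copies of the projective $D(E)$-module $C_c^\infty(D(E))$. Integration identifies its coinvariants with $\text{c-ind}_{U(E)}^{G(E)/D(E)}\psi$. Inducing this to $H(E)$ gives $\text{c-ind}_{U(E)}^{H(E)}\psi$.

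In both cases $e_Pf_!\mathcal W_G\cong e_P\mathcal W_H$ for all $P$. So the two objects agree on every component of $\mathrm{Par}_H$. This proves Theorem A. ∎

## 5. Proof of Theorem B

For the next two lemmas, assume that $\hat H\to\hat G$ is surjective. Its kernel $\Delta$ is central and diagonalizable. Put $\mathsf A=Z^1(W,\Delta)$, a diagonalizable group of finite type.

**Lemma 5.1.**

1. *If $\Lambda$ is a field, then $Z_H^P$ is an $\mathsf A$-torsor over an open and closed subscheme of $Z_G^P$.*
2. *Suppose $\Delta$ is a torus, and fix a connected component of $Z^1(W_E,\hat G)$. For small $P$, the map $Z_H^P\to Z_G^P$ is an $\mathsf A$-torsor over that component.*

*Proof.* Present $W$ with $r$ generators and $s$ relations. Locally in the fppf topology on $Z_G^P$, lift the values of the universal cocycle at the generators to $\hat H$. Evaluating the relations gives a section of $\Delta^s$. Changing the lifts changes it through a homomorphism $\delta:\Delta^r\to\Delta^s$ with kernel $\mathsf A$. We obtain a morphism $o:Z_G^P\to\mathrm{coker}\,\delta$, and $Z_H^P$ is an $\mathsf A$-torsor over $o^{-1}(1)$.

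Choose a $W$-stable central torus $S\subset\hat H$ such that $\hat H_{\rm der}\times S\to\hat G$ is an isogeny. Lifting through this isogeny shows that $o$ factors through a finite subgroup scheme. So $o$ is locally constant in characteristic $0$, which proves (1).

For (2), the generic fibre of the component has finitely many connected components. Each contains a cocycle that is trivial on an open subgroup of inertia, with values in an algebraically closed field $k$. To see this, scale the monodromy operator to $0$ in the Weil–Deligne description [FS, VIII.2.5].

Such a cocycle lifts to $\hat H(k)$, because $H^2(W_E,\Delta(k))=0$ by Tate's theorem. We recall the argument. The discrete module $\Delta(k)$ is an extension of a $\mathbb Q$-vector space by $X_*(\Delta)\otimes\mathbb Q/\mathbb Z$. The vector space has no $H^2$. For the torsion module, Weil and Galois cohomology agree, and its $H^2$ is $H^3(\mathrm{Gal}_E,X_*(\Delta))$. This vanishes because $E$ has strict cohomological dimension $2$.

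Thus, for small $P$, the map $o$ is trivial on the generic fibre of the component. By flatness it is trivial on the component. ∎

Let $\mathcal X\subset\mathrm{Par}_G^P$ be an open and closed substack over which $Z_H^P\to Z_G^P$ is an $\mathsf A$-torsor. Let $\mathcal Y\subset\mathrm{Par}_H^P$ be its preimage. Then $\varphi:\mathcal Y\to\mathcal X$ is faithfully flat. Write $R,\mathcal C,\mathcal D$ for the factors of $\mathcal R_G,\mathcal C_G,\mathcal D_G$ at $\mathcal X$. Write $R',\mathcal C',\mathcal D'$ for the corresponding factors for $H$ at $\mathcal Y$.

**Lemma 5.2.** *Suppose $\Lambda$ is a field or $\Delta$ is a torus.*

1. *A coherent complex $F$ on $\mathcal X$ has nilpotent singular support if and only if $\varphi^*F$ does.*
2. *The unit $1\to\varphi_*1$ in $R$ has a retraction.*
3. *The functor $R'\otimes_R\mathcal C\to\mathcal C'$ is fully faithful. It is an equivalence if $\Lambda$ is a field.*

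*Proof.* Let $Z'\to Z$ be the $\mathsf A$-torsor of affine schemes underlying $\varphi$.

(1) The condition is vacuous in characteristic $0$ [FS, VIII.2.11], so let $\Delta$ be a torus. The singular support of $F$ is the support of $\mathrm{Ext}_Z^*(F,F)$ over $\mathrm{Sym}\,H^1(L_{Z/\Lambda}^\vee)$, acting by obstruction classes [FS, VIII.2.2].

By flatness, $\mathrm{Ext}^*_{Z'}(\varphi^*F,\varphi^*F)=\varphi^*\mathrm{Ext}_Z^*(F,F)$. By naturality of obstruction classes, the action on it factors through
$$H^1(L_{Z'/\Lambda}^\vee)\to\varphi^*H^1(L^\vee_{Z/\Lambda}).$$
This map is surjective because $Z'\to Z$ is a flat local complete intersection morphism. Hence the singular support of $\varphi^*F$ is the pullback of that of $F$, embedded by the dual map.

By local duality [FS, VIII.2.10], that embedding is induced by $\hat{\mathfrak g}^*\subset\hat{\mathfrak h}^*$. The $\hat H$-orbit of an element of $\hat{\mathfrak g}^*$ is its $\hat G$-orbit. Nilpotence means that the orbit closure contains $0$, so the two notions agree.

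(2) Decompose $\mathcal O(Z')=\bigoplus_{\chi\in X^*(\mathsf A)}\mathcal L_\chi$. The $\mathcal L_\chi$ are $\hat H$-equivariant line bundles on $Z$, and $\mathcal L_0=\mathcal O$. For a representation $V$ of $\hat H$, the quasi-coherent pushforward of $V$ to $\mathcal X$ is the sum of vector bundles
$$\bigoplus_\chi V_\chi,\qquad V_\chi=(\mathcal L_\chi\otimes V)^\Delta.$$
On a noetherian stack, Hom out of a coherent complex commutes with direct sums of uniformly bounded below complexes. So this sum, formed in $R$, also computes $\varphi_*V\in R$. Taking $V=1$ proves (2).

(3) By the same fact and the projection formula, for $F,F'\in\mathrm{Coh}_{\rm Nilp}(\mathcal X)$ we have
$$\mathrm{Hom}_{\mathcal C}(F,\varphi_*V\otimes F')=\bigoplus_\chi\mathrm{Hom}_{\mathcal X}(F,V_\chi\otimes F')=\mathrm{Hom}_{\mathcal Y}(\varphi^*F,V\otimes\varphi^*F').$$
The left side is $\mathrm{Hom}(1\otimes F,V\otimes F')$ in $R'\otimes_R\mathcal C$. The $V$ are dualizable and generate $R'$, so the functor is fully faithful.

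Now let $\Lambda$ be a field. Then $\mathcal C'=\mathrm{IndCoh}(\mathcal Y)$ satisfies smooth descent [DG]. Suppose $F\in\mathcal C'$ is right orthogonal to the image. Then $\varphi_*(V\otimes F)=0$ for all $V$. Passing to the colimit $V=\mathcal O(\hat H)$ gives $g_*(F|_{Z'})=0$, where $g:Z'\to\mathcal X$ is smooth and affine.

Such a $g_*$ is conservative. Indeed, after smooth base change, $g$ is a smooth map of affine schemes. The structure sheaf of its diagonal is then a perfect complex on an affine scheme. So any object $F_0$ lies in the thick subcategory generated by $g^*g_*F_0$. Hence $F=0$. ∎

**Lemma 5.3.** *Let $R\to R'$ be a map of rigid categories such that $1\to\varphi_*1$ has a retraction. Let $u$ be a linear functor between compactly generated $R$-modules. If $R'\otimes_Ru$ preserves compact objects, then so does $u$. If $R'\otimes_Ru$ is an equivalence, then so is $u$.*

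*Proof.* On any $R$-module, the unit $\mathrm{id}\to\varphi_*\varphi^*$ splits naturally. So $\varphi^*$ is conservative, and $\mathrm{Hom}(A,-)$ is a retract of $\mathrm{Hom}(\varphi^*A,\varphi^*(-))$. Thus $\varphi^*$ preserves and reflects compactness, which gives the first claim.

For the second, $u$ then has a linear right adjoint, and the adjunction commutes with base change. Its unit and counit become invertible after the conservative functor $\varphi^*$. ∎

**Proof of B(1).** Apply Lemmas 5.1(1) and 5.2(3) to $G_{\rm sc}\to G$ and to $G_{\rm sc}\to H$. This gives
$$\mathcal C_H\simeq\mathcal R_H\otimes_{\mathcal R_{G_{\rm sc}}}\mathcal C_{G_{\rm sc}}\simeq\mathcal R_H\otimes_{\mathcal R_G}\mathcal C_G,$$
compatibly with structure sheaves. Now base change $\mathrm{CLL}(G,\psi)$ and use Theorem A. ∎

**Proof of B(2).** Work on one component $\mathcal X$ of $\mathrm{Par}_G$, and choose $P$ by Lemma 5.1(2). Theorem A gives $\mathcal D'=R'\otimes_R\mathcal D$ and $a_H=R'\otimes_Ra_G$.

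Let $\mathbb E:\mathcal D'\simeq\mathcal C'$ be the given equivalence. Then $\mathbb E\,a_H$ is the inclusion $i:R'\to\mathcal C'$, which preserves compact objects. By Lemmas 5.2(2) and 5.3, so does $a_G$. Hence its right adjoint $c:\mathcal D\to R$ is linear, and $R'\otimes_Rc=i^R\,\mathbb E$, where $i^R$ is right adjoint to $i$.

Let $\rho$ denote the realization functor from $\mathrm{Ind}\,\mathrm{Perf}$ to $\mathrm{QCoh}$. For $F\in\mathrm{Coh}_{\rm Nilp}(\mathcal Y)$, the object $\rho\, i^RF$ is the filtered colimit of all perfect complexes mapping to $F$. This colimit is $F$. Indeed, $\mathcal Y$ has the resolution property, so every coherent complex receives a map from a perfect complex that is surjective on all cohomology sheaves. Applying this to $F$ gives surjectivity on cohomology. Applying it to the fibre of a map from a perfect complex to $F$ gives injectivity.

For compact $A\in\mathcal D$ we therefore have
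$$\varphi^*\rho\, c(A)\cong\mathbb E(1\otimes A),$$
naturally and $\mathrm{Perf}(\mathcal X)$-linearly. By faithful flatness and Lemma 5.2(1), $\rho\,c(A)$ lies in $\mathrm{Coh}_{\rm Nilp}(\mathcal X)$. Let $\mathbb L:\mathcal D\to\mathcal C$ be the ind-extension of $\rho\,c$ from compact objects. The composite
$$\mathcal D'\xrightarrow{R'\otimes\mathbb L}R'\otimes_R\mathcal C\longrightarrow\mathcal C'$$
is $\mathbb E$, and its second arrow is fully faithful. Hence both arrows are equivalences. By Lemma 5.3, $\mathbb L$ is an equivalence.

Finally, the unit map $\mathcal O\to\mathbb L(\mathcal W_G)$ is invertible after applying $\varphi^*$, and hence is invertible. ∎

**Proof of B(3).** By Theorem A, $a_H$ over $\Omega'$ is the base change of $a_G$ over $\Omega$. This gives the first assertion. For the converse, the retraction of Lemma 5.2(2) persists over $\Omega$, so Lemma 5.3 applies on each component. ∎

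## 6. Proofs of the corollaries

**Proof of Corollary C.** Embed $Z(G)$ in an induced torus $S$, and put $H=(G\times S)/Z(G)$. Then $G\to H$ is a closed immersion and an ad-isomorphism, and $Z(H)=S$. So (1) follows from B(2).

Let $\Lambda$ be a field. By B(1) and B(2), the conjectures for $G_{\rm der}$, $G$ and $H$ with datum $\psi$ are equivalent. By B(1) they follow from the conjecture for $G_{\rm sc}$. By Hilbert 90, $H(E)\to H_{\rm ad}(E)$ is surjective, so all Whittaker data of $H$ are conjugate. This proves (2).

Part (3) follows from (2) and the main theorem of [HM], which says that (Eis) implies the conjecture for $\mathrm{GL}_n$. ∎

**Proof of Corollary D.** The set $\Omega_{\mathrm{GL}_n}$ is open by [Z2], and it is stable under twisting by characters. Take $\mathcal Y\to\mathcal X$ as in §5 for $\mathrm{SL}_n\subset\mathrm{GL}_n$. Then $\mathrm{Spec}\,\mathcal O(\mathcal X)$ is the quotient of $\mathrm{Spec}\,\mathcal O(\mathcal Y)$ by the diagonalizable group $\mathsf A=\mathrm{Hom}(W,\mathbb G_m)$.

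Taking determinants shows that all stabilizers lie in the finite group $\mathsf A[n]$. So all geometric orbits are closed, and every invariant open subset is the preimage of an open subset. Hence $\Omega_{\mathrm{SL}_n}$ is open, with preimage $\Omega_{\mathrm{GL}_n}$. By definition, $\Omega_G$ is its preimage in $Y_G$.

Next we identify the spectral side over $\Omega_G$. The stabilizers over $\Omega_{\mathrm{GL}_n}$ are tori, and $n$ is invertible. So the stabilizers over $\Omega_G$ are successive extensions of groups of multiplicative type and finite groups of invertible order. Perfect complexes with quasi-compact support there are consequently compact [HR, Theorem C], and are generated by representations of $\hat G$.

Since $n$ is invertible, nilpotent elements of $\hat{\mathfrak g}^*$ lie in $\mathfrak{pgl}_n^*\subset\mathfrak{gl}_n^*$. Over $\Omega_{\mathrm{GL}_n}$ there are no nonzero nilpotent singular directions [Z2], so there are none over $\Omega_G$. By [FS, VIII.2.9], both $\mathcal R_G$ and $\mathcal C_G$ become $\mathrm{Ind}\,\mathrm{Perf}^{\rm qc}(\mathrm{Par}_G|_{\Omega_G})$ over $\Omega_G$.

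It thus suffices to show that $a_G$ is an equivalence over $\Omega_G$. For $\mathrm{GL}_n$ this is the main theorem of [Z2]. Apply the converse in B(3) to $\mathrm{SL}_n\to\mathrm{GL}_n$, and then the direct implication to $\mathrm{SL}_n\to G$. ∎

## References

* [Ca] N. Castro, *The categorical Fargues–Scholze correspondence at generic parameters*, arXiv:2610.38954.
* [DE] P. Dillery, A. Eteve, *The extended Fargues–Scholze spectral action*, arXiv:2608.02708.
* [DG] V. Drinfeld, D. Gaitsgory, *On some finiteness questions for algebraic stacks*, Geom. Funct. Anal. 23 (2013).
* [FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
* [Fu] R. Fu, *Two categorifications of the local Langlands correspondence for tori*, arXiv:2511.07478.
* [GR] D. Gaitsgory, N. Rozenblyum, *A study in derived algebraic geometry*, Vol. I, AMS, 2017.
* [GRa] D. Gaitsgory, S. Raskin, *Proof of the geometric Langlands conjecture V: the multiplicity one theorem*, arXiv:2409.09856.
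* [HM] D. Hansen, L. Mann, *The categorical local Langlands conjecture*, arXiv:2606.00983.
* [HR] J. Hall, D. Rydh, *Algebraic groups and compact generation of their derived categories of representations*, Indiana Univ. Math. J. 64 (2015).
* [HSX] D. Helm, M. Solleveld, Y. Xu, *A generic categorical local Langlands correspondence for quasi-split reductive groups*, arXiv:2606.10149.
* [Z1] K. Zou, *The categorical form of Fargues' conjecture for tori*, arXiv preprint, 2022.
* [Z2] K. Zou, *Categorical local Langlands for $\mathrm{GL}_n$ for parameters of Langlands–Shahidi type with integral coefficients*, arXiv:2504.06499.
* [Z3] K. Zou, *On the action of the center in the $\ell$-adic categorical Langlands program*, arXiv:2606.22747.
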